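\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}

\title{\Large\bf Non-coercive first order Nash systems:\\ classical solutions and failure of the Mean Field limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the deterministic $N$-player games that first order Mean Field Games, coercive or not, are meant to approximate. Suppose that the terminal cost of each player increases, at a rate bounded below, when another player moves in one fixed admissible direction. For $N\ge5$, Lipschitz data and any horizon, we prove that the Nash system has infinitely many $C^1$ solutions. Each of them gives an exact Nash equilibrium in bounded continuous feedback strategies. More precisely, every strictly feasible profile of costs with the same monotonicity is a uniform limit of such solutions. As $N\to\infty$, the population can therefore be made to follow any prescribed admissible Lipschitz flow, even when the Mean Field Game is monotone and has a unique smooth solution. The proof is by convex integration.
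\end{abstract}

\section{Introduction}

The subject of this paper is the first order Nash system
\begin{equation}\label{Nash}
\left\{\begin{array}{ll}
-\partial_tv^i+\frac12|X_iv^i|^2+\sum_{l\ne i}X_lv^l\cdot X_lv^i=f^i(x)&\quad\text{in }[0,T)\times\R^{Nd},\\[3pt]
v^i(T,x)=g^i(x)&\quad\text{on }\R^{Nd},
\end{array}\right.
\end{equation}
where $i=1,\dots,N$ and $x=(x_1,\dots,x_N)$. Here $Y_1,\dots,Y_k$ are vector fields on $\R^d$, $X_{la}$ is $Y_a$ acting on the variable $x_l$, and $X_l=(X_{l1},\dots,X_{lk})$. The system describes the feedback equilibria of the game in which player $i$ has the dynamics
\begin{equation}\label{dyn}
x_i'(s)=\sum_{a=1}^k\alpha_{ia}(s)Y_a(x_i(s))
\end{equation}
and the cost
\begin{equation}\label{cost}
\int_t^T\Big[\frac12|\alpha_i(s)|^2+f^i(x(s))\Big]ds+g^i(x(T)).
\end{equation}
In the symmetric case
\begin{equation}\label{sym}
f^i(x)=F(x_i,m^N_x),\qquad g^i(x)=G(x_i,m^N_x),\qquad m^N_x:=\frac1N\sum_l\delta_{x_l},
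\end{equation}
its formal limit as $N\to\infty$ is the Mean Field Game (MFG) system \cite{LL,HMC}
\begin{equation}\label{MFG}
\left\{\begin{array}{l}
-\partial_tu+H(y,Du)=F(y,m),\qquad \partial_tm-\diver(m\,\partial_pH(y,Du))=0,\\[3pt]
m(0)=m_0,\qquad u(T,y)=G(y,m(T)),
\end{array}\right.
\end{equation}
with $H(y,p)=\frac12\sum_a(p\cdot Y_a(y))^2$. This Hamiltonian is not coercive where the $Y_a$ fail to span $\R^d$. For the Grushin fields $Y_1=\partial_1$, $Y_2=h(y_1)\partial_2$, Mannucci, Marchi, Mariconda and Tchou \cite{MMMT} solved \eqref{MFG} and showed that $m$ is transported by the optimal flow. Other degenerate dynamics are treated in \cite{AMMT,MMT}.

The interpretation of \eqref{MFG} as a limit of feedback equilibria raises two questions: whether \eqref{Nash} has solutions, and whether they converge.

With a non-degenerate individual noise, the Nash system is uniformly parabolic. Convergence was then proved by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} and, to weak equilibria and without monotonicity, by Lacker \cite{La}. Cirant, Jackson and Redaelli \cite{CJR} let the noise vanish with $N$ in displacement monotone games. Without noise, Fischer and Silva \cite{FS} proved convergence when each player observes only their own state. Much less is known about \eqref{Nash} itself. It is in general not hyperbolic, and its linearization is ill posed \cite{Br}. The existence results that we know of concern special situations, such as linear-quadratic games, analytic data for short times, or a scalar state variable \cite{BS,CP}.

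We answer both questions for a class of games with externalities: classical solutions exist globally, and their limits are essentially arbitrary. This is a ``folk theorem''. Such theorems usually rest on strategies that remember and punish past deviations \cite{FLM,BCR}. In that form they were used in \cite{CR,DGG} to obtain limits that are not MFG equilibria, for ergodic and for discrete games. A multiplicity of smooth stationary equilibria is also known for scalar games with infinite horizon \cite{TM}, where there is no terminal condition. In our setting the horizon is finite, and the strategies are continuous functions of the time and the current state.

\medskip
\noindent\underline{Notations and Assumptions}. The space $\mathcal P_1$ of probability measures on $\R^d$ with a first moment carries the Kantorovich distance ${\bf d}_1$. We set $Z=[0,T)\times\R^{Nd}$ and $z=(t,x)$. The symbol $D$ is the gradient in $x$, and for $\beta=(\beta_1,\dots,\beta_N)\in(\R^k)^N$ we write $D_\beta=\partial_t+\sum_l\beta_l\cdot X_l$. Assumptions (H1) and (H2) are always in force, while (H3) and (H4) concern the case \eqref{sym}.
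\begin{itemize}
\item[(H1)] We have $k\le d$ and $Y_a=h_a(y)\big(\partial_a+\sum_{n>k}c_{an}(y)\partial_n\big)$, with $h_1\equiv1$. The functions $h_a$, $c_{an}$ and all their derivatives are bounded. The functions $h_2,\dots,h_k$ may vanish.
\item[(H2)] Either $N\ge5$, or $N\ge2$, $k\ge2$ and $h_2\equiv1$.
\item[(H3)] $F$ and $G$ are Lipschitz on $\R^d\times\mathcal P_1$, and $F$ is bounded.
\item[(H4)] There is $c>0$ such that $X_{l1}[G(x_i,m^N_x)]\ge c/N$ a.e., for all $N$ and all $l\ne i$.
\end{itemize}

\begin{example}\label{ex}
Assumption (H1) covers $H=\frac12|p|^2$ in every dimension, the Grushin dynamics of \cite{MMMT} with smooth $h$, and Heisenberg type fields with bounded coefficients. If $G_0$ is Lipschitz, then
\[
G(y,m)=G_0(y,m)+K\int y'_1\,m(dy')
\]
satisfies (H4) for large $K$. The last term is a cost shared by everybody. In \eqref{MFG} it only adds a constant to $u$, and it does not affect Lasry--Lions or displacement monotonicity. If $F=G_0=0$, any $K>0$ will do. In that case the only solution of \eqref{MFG} has $u$ constant and $m(t)\equiv m_0$.
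\end{example}

\begin{definition}
A \emph{classical solution} of \eqref{Nash} is a Lipschitz map $v:[0,T]\times\R^{Nd}\to\R^N$ which is $C^1$ in $Z$ and satisfies \eqref{Nash} at every point. Its \emph{equilibrium trajectories} are the solutions of \eqref{dyn} with the feedbacks $\alpha_i=-X_iv^i$, from any initial point in $Z$.
\end{definition}

These feedbacks form a Nash equilibrium from every initial point (Proposition~\ref{verif}). Our main result is the following.

\begin{theorem}\label{main}
Assume {\rm(H1)--(H4)} and \eqref{sym}, and let $T>0$ be arbitrary.
\begin{enumerate}
\item System \eqref{Nash} has infinitely many classical solutions.
\item Let $b:[0,T]\times\R^d\to\R^k$ be any bounded Lipschitz map. There are classical solutions $v^N$, $N\ge5$, with the following property. If $x^N(\cdot)$ are equilibrium trajectories of $v^N$ and $m^N_{x^N(0)}\to m_0$ in $\mathcal P_1$, then $m^N_{x^N(t)}$ converges in $\mathcal P_1$, uniformly in $t$, to the image of $m_0$ under the flow of
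\begin{equation}\label{flow}
y'=\sum_ah_a(y)\,b_a(t,y)\,Y_a(y).
\end{equation}
\end{enumerate}
\end{theorem}

For the Grushin dynamics, \eqref{flow} reads $y_1'=b_1$, $y_2'=h^2(y_1)b_2$. This is the characteristic flow of \cite{MMMT} with $-Du$ replaced by an arbitrary field. The limits of the value functions are just as free.

\begin{theorem}\label{values}
Let $F$ be bounded and Lipschitz, and let $V$ be any Lipschitz function on $[0,T]\times\R^d\times\mathcal P_1$. Take $G$ as in Example~\ref{ex} with $G_0=V(T,\cdot,\cdot)$. If $K$ is large enough, then for every $N\ge5$ the system \eqref{Nash}, \eqref{sym} has a classical solution with
\[
\Big|v^i(t,x)-V(t,x_i,m^N_x)-K\int y_1\,m^N_x(dy)\Big|\le\frac1N\qquad\text{for all }i,t,x.
\]
\end{theorem}

Both theorems follow from an $h$-principle which needs no symmetry.

\begin{theorem}\label{hp}
Let the $f^i$ be bounded and Lipschitz. Let $\bar v:[0,T]\times\R^{Nd}\to\R^N$ be Lipschitz with $\bar v^i(T,\cdot)=g^i$, and let $\bar\beta_{la}=h_a(x_l)b_{la}(t,x)$ with $b_{la}$ bounded and Lipschitz. Suppose that, for some $c>0$, a.e.\ and for all $i$,
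\begin{equation}\label{feas}
-D_{\bar\beta}\bar v^i\ge\tfrac12|\bar\beta_i|^2+f^i+c,\qquad\qquad X_{l1}\bar v^i\ge c\quad(l\ne i).
\end{equation}
Then for every $\eps>0$ there is a classical solution $v$ of \eqref{Nash} with $|v-\bar v|\le\eps$, all of whose equilibrium trajectories satisfy
\begin{equation}\label{track}
\Big|x_l(s)-x_l(t)-\int_t^s\sum_a\bar\beta_{la}(r,x(r))Y_a(x_l(r))\,dr\Big|\le\eps\qquad\text{for all }l\text{ and }t\le s.
\end{equation}
\end{theorem}

\begin{remark}
The first inequality in \eqref{feas} only says that some joint plan $\bar\beta$ costs each player less than $\bar v^i$. With $c=0$ it is necessary (Proposition~\ref{nec}). Some externality is also necessary. Indeed, if $F$ and $G$ do not depend on $m$, Proposition~\ref{verif} forces $v^i$ to be the value function of an individual control problem, which is in general not $C^1$. Note that (H4) excludes bounded $G$. We claim no regularity beyond $C^1$, and the feedbacks need not have a limit at $t=T$.
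\end{remark}

The method is convex integration, which originates with Nash \cite{N} and Gromov \cite{Gr} and was carried over to continuous solutions of the Euler equations by De Lellis and Sz\'ekelyhidi \cite{DS}. From Isett \cite{Is} we take the idea of phases transported by the flow over short time intervals. The constructions of Sections 3 and 4 are specific to games. Roughly, a player is made to oscillate rapidly, and is kept from stopping by the reaction of a second player, whose effort is in turn repaid by a much smaller motion of the first.

Section 2 introduces a relaxed form of \eqref{Nash} and two elementary ways of modifying it. In Section 3 we reduce a large error to a small one, and in Section 4 we remove the small error. The theorems are proved in Section 5. The Appendix contains the proof of the oscillation lemma and the necessity of feasibility.

\section{Formulation of the relaxed problem}

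\subsection{Classical solutions and feedback equilibria}

\begin{proposition}\label{verif}
Let $v$ be a classical solution and $(t,x)\in Z$. Let the players $l\ne i$ use $\alpha_l=-X_lv^l$, and let player $i$ use either $\alpha_i=-X_iv^i$ or any control in $L^2$. Then \eqref{dyn} has a solution on $[t,T]$ starting from $x$. Along every such solution the cost \eqref{cost} is at least $v^i(t,x)$, with equality if player $i$ uses $\alpha_i$.
\end{proposition}

\begin{proof}
The feedbacks are bounded and continuous in $Z$, so Carath\'eodory's theorem gives a solution. If $\tilde\alpha$ is the control of player $i$, the chain rule and \eqref{Nash} give
\[
\frac d{ds}v^i(s,x(s))+\frac12|\tilde\alpha|^2+f^i=\frac12|\tilde\alpha-\alpha_i(s,x(s))|^2 .
\]
It remains to integrate over $[t,T]$.
\end{proof}

\subsection{Configurations, slack and mismatch}

Let $\A$ be the algebra of bounded smooth functions on $Z$ whose derivatives are bounded on $\{t\le T'\}$ for each $T'<T$. We add to the $N$ players a finite set of \emph{observers}, which will serve to prove \eqref{track}. An observer $\iota$ has a bounded Lipschitz running cost $f^\iota(t,x)$, but no state and no control. The index $\iota$ ranges over players and observers, while $i,j,l$ are always players.

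\begin{definition}
A \emph{configuration} consists of functions $v^\iota$ whose first derivatives belong to $\A$, and of controls $\beta_l\in\A^k$. Its \emph{slacks}, \emph{mismatches} and \emph{externalities} are, respectively,
\[
R^\iota=-D_\beta v^\iota-\tfrac12|\beta_\iota|^2-f^\iota,\qquad \mu_l=\beta_l+X_lv^l,\qquad P^\iota_l=X_lv^\iota\quad(\iota\ne l).
\]
For an observer, $\beta_\iota$ and $\mu_\iota$ are understood to be zero. The family $(P^\iota_{la})_{\iota\ne l}$ is called \emph{column} $(l,a)$. The configuration is \emph{balanced} if all the mismatches vanish.
\end{definition}

The equations in \eqref{Nash} say that the mismatches and the slacks of the players vanish. We allow slacks of either sign. Each $R^\iota$ is a uniform limit of elements of $\A$. When a parameter in $\A$ is defined in terms of $R^\iota$, we tacitly use a sufficiently close approximation.

\begin{lemma}[Change of control]\label{control}
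If $v$ is kept and $\beta$ is replaced by $\beta+e$, then $\mu_l$ increases by $e_l$, the externalities do not change, and $R^\iota$ increases by
\[
-\sum_{l\ne\iota}P^\iota_l\cdot e_l+\tfrac12|\mu_\iota|^2-\tfrac12|\mu_\iota+e_\iota|^2 ,
\]
the last two terms being absent for an observer.
\end{lemma}

This is immediate from the definitions.

By a \emph{step} we mean a passage from one configuration to another which depends on a tolerance $\eps>0$ that we are free to choose. In a step, $v$ changes by at most $\eps(T-t)$. The sign $\approx$ and the words ``almost unchanged'' mean equality up to $\eps$, uniformly in $Z$. In a sequence of steps, each tolerance is chosen after all the other parameters of that step.

\begin{lemma}[Oscillation]\label{osc}
Let $\xi$ be a linear function on $\R^{Nd}$. Let each $\gamma^\iota(z,s)$ be a finite sum of products of an element of $\A$ and a smooth function of $s\in[0,1]$ with zero mean. Starting from any configuration, there are a step and a function $S\in\A$ with values in $[0,1]$ such that:
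\begin{enumerate}
\item $Dv^\iota$ increases by $\approx\gamma^\iota(z,S(z))\,D\xi$;
\item $\mu_l$ increases by exactly $\gamma^l(z,S(z))\,X_l\xi$;
\item all the slacks are almost unchanged.
\end{enumerate}
\end{lemma}

The proof is in Appendix A. By (H1), the coordinate $\xi=x_{ia}$, $a\le k$, satisfies $X_{la'}\xi=\delta_{li}\delta_{aa'}h_a(x_i)$. Up to the tolerance, this choice of $\xi$ affects only $\mu_{ia}$ and column $(i,a)$.

\section{Reduction of the slack}

\subsection{The basic step}

For $M>1$ put $\eta=\sqrt{1-M^{-2}}$ and $\kappa_M(s)=1+\eta\cos2\pi s$. Then
\begin{equation}\label{kappa}
\int_0^1\kappa_M\,ds=\int_0^1\frac{ds}{M\kappa_M}=1,\qquad \kappa_M\le2,\qquad \frac1{2M}\le\frac1{M\kappa_M}\le2M .
\end{equation}

\begin{lemma}\label{basic}
Fix a configuration, a player $i$, an index $a$ with $h_a\equiv1$, a number $M>1$ and $\nu\in\A$. Write $\mu=\mu_{ia}$, $p^\iota=P^\iota_{ia}$ and
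\[
\varrho=\frac{M\mu-\nu}{M-1},\qquad \ell=\frac{(\mu-\nu)^2}{2(M-1)},\qquad \kappa=\kappa_M(S),\qquad q=\frac{\varrho^2-\nu^2}2\Big(\kappa^2-\frac1M\Big).
\]
For a suitable $S\in\A$ with values in $[0,1]$, either of the following can be achieved by a step.
\begin{itemize}
\item[(a)] $\mu_{ia}$ becomes $\nu\kappa$, each $p^\iota$ becomes $\approx p^\iota/(M\kappa)$, and $R^i$ increases by $\approx q-\ell$.
\item[(b)] Suppose that $j\ne i$, that $\mu_j=0$, and that the functions $\pi^\iota:=P^\iota_{j1}$ satisfy $\inf|\pi^i|>0$. Then $\mu_{ia}$ becomes $\nu\kappa$ and $\mu_{j1}$ becomes $q/\pi^i$. The slack $R^i$ decreases by $\approx\ell$, and $R^j$ decreases by $\approx\frac12(q/\pi^i)^2$. Finally $p^j$ becomes $\approx p^j/(M\kappa)$ and, for $\iota\ne i,j$, $p^\iota$ becomes
\[
\approx\frac{p^\iota}{M\kappa}+\frac{\pi^\iota(\varrho+\nu)}{2\pi^i}\Big(\kappa-\frac1{M\kappa}\Big).
\]
\end{itemize}
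In both cases the other mismatches are unchanged, and the other slacks and externalities are almost unchanged. Up to the tolerance, $Dv^i$ changes by at most $\eta|\varrho|$, and $Dv^\iota$, $\iota\ne i$, changes by as much as $p^\iota$.

If $\nu=0$ and $\mu\in h_a(x_i)\A$, the conclusions of {\rm(a)} on mismatches, slacks and externalities hold without the assumption $h_a\equiv1$.
\end{lemma}

In case (b) we call $j$ the \emph{enforcer} of $i$.

\begin{proof}
The definitions give
\begin{equation}\label{ident}
\frac{\varrho-\nu}M=\varrho-\mu,\qquad \frac{\mu^2-\varrho^2}2+\frac{\varrho^2-\nu^2}{2M}=\frac{(\varrho-\mu)(\nu-\mu)}2=-\ell .
\end{equation}

(a) First add $\varrho-\mu$ to $\beta_{ia}$, so that $\mu_{ia}$ becomes $\varrho$. Next apply Lemma~\ref{osc} with $\xi=x_{ia}$ and
\[
\gamma^i=\varrho\,(\kappa_M(s)-1),\qquad \gamma^\iota=p^\iota\Big(\frac1{M\kappa_M(s)}-1\Big)\quad(\iota\ne i).
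\]
These functions have zero mean by \eqref{kappa}, and now $\mu_{ia}=\varrho\kappa$. Finally add $(\nu-\varrho)\kappa$ to $\beta_{ia}$. By Lemma~\ref{control} and \eqref{ident}, the total increase of $R^\iota$, $\iota\ne i$, is
\[
\approx-p^\iota(\varrho-\mu)+\frac{p^\iota}{M\kappa}(\varrho-\nu)\kappa=0 .
\]
That of $R^i$ is $\approx\frac12(\mu^2-\varrho^2)+\frac12(\varrho^2-\nu^2)\kappa^2=q-\ell$.

(b) For $\iota\ne i,j$ add to $\gamma^\iota$ the term
\[
\frac{\pi^\iota(\varrho+\nu)}{2\pi^i}\Big(\kappa_M(s)-\frac1{M\kappa_M(s)}\Big),
\]
which also has zero mean. The same computation shows that these $R^\iota$ now increase by $\approx\pi^\iota q/\pi^i$. Then add $q/\pi^i$ to $\beta_{j1}$. By Lemma~\ref{control} this cancels those increases, subtracts $\approx q$ from $R^i$, and subtracts $\frac12(q/\pi^i)^2$ from $R^j$.

For the last assertion, observe that $\varrho$ and all the $p^\iota$ then belong to $h_a(x_i)\A$. We may therefore remove the factor $h_a(x_i)$ from $\gamma$ before applying Lemma~\ref{osc}.
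\end{proof}

Two instances of (a) will be used repeatedly.

\smallskip\noindent\emph{Removal.} With $\nu=0$ and $M\ge2$, the mismatch $\mu_{ia}$ becomes zero. Column $(i,a)$ is multiplied by a factor in $[\frac1{2M},2M]$, up to the tolerance. Since $|\varrho|\le2|\mu|$,
\begin{equation}\label{removal}
-3\mu^2/M\le q-\ell\le8\mu^2 .
\end{equation}
For large $M$, a mismatch is thus removed with an arbitrarily small loss of slack, although possibly with a large gain.

\smallskip\noindent\emph{Conversion.} If $\mu=0$ and $M=2$, then $\varrho=-\nu$, $q=0$ and $\ell=\nu^2/2$. When $R^i\ge2\delta>0$, either choice $\nu=\pm\sqrt{2(R^i-\delta)}$ gives $R^i\approx\delta$ and creates the mismatch $\nu\kappa$.

\subsection{Reduction by means of an enforcer}

It remains to remove the mismatch created by a conversion without giving the slack back. For $\vartheta\in(0,1)$ fix smooth functions $\zeta,\omega$ on $[0,1]$ such that
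\begin{equation}\label{zeta}
0\le\zeta\le1+\vartheta,\qquad\int_0^1\zeta=1,\qquad\int_0^1\omega=0,\qquad\omega=1\ \text{ on }\{\zeta\ne0\}.
\end{equation}
To obtain them, take $\zeta$ vanishing on a short interval and correct the mean of $\omega$ there.

\begin{lemma}\label{burn}
Consider a balanced configuration, players $i\ne j$, and an index $a$ with $h_a\equiv1$. Suppose that $\inf|P^i_{j1}|>0$ and $R^i\ge2\delta>0$. There is a step leading to a balanced configuration such that:
\begin{enumerate}
\item $R^i\approx\delta$, and the other slacks are almost unchanged;
\item column $(j,1)$ is multiplied by a factor in $[\frac14,4]$, up to the tolerance;
\item the columns other than $(i,a)$ and $(j,1)$ are almost unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
A conversion in $(i,a)$ gives $R^i\approx\delta$ and a mismatch $\mu=\mu_{ia}$. Let $A$ be a large constant. Apply Lemma~\ref{osc} with $\xi=x_{ia}$, $\vartheta=\frac12$ and
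\[
\gamma^i=\mu\,(\zeta(s)-1),\qquad\gamma^j=A\,\omega(s),\qquad\gamma^\iota=0\quad(\iota\ne i,j).
\]
The mismatch becomes $\mu\zeta(S)$. Let $\Omega$ be the set where it is not zero. By \eqref{zeta}, $P^j_{ia}\ge A-C$ on $\Omega$. The mismatch and all the other externalities are bounded by $C$. Here and below, $C$ does not depend on $A$.

Apply Lemma~\ref{basic}(b) in $(i,a)$ with $\nu=0$ and enforcer $j$. We take $M$ so large, independently of $A$, that $\ell$ is as small as desired. Then remove the resulting mismatch $\mu_{j1}=q/\pi^i$ with parameter $M=2$. The configuration is now balanced, and points 2 and 3 hold. Point 1 holds except for $R^j$, which has increased by $\approx E$, where $E\in\A$ is the sum of the changes given by Lemma~\ref{basic} in these two steps. Since $q$ vanishes outside $\Omega$, the function $p:=P^j_{ia}$ of the present configuration and $E$ satisfy
\[
|E|\le C,\qquad E=0\ \text{ outside }\Omega,\qquad p\ge A/C-C\ \text{ on }\Omega .
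\]
Moreover $|P^\iota_{ia}|\le C$ for $\iota\ne i,j$.

Now add $e=Ep/(1+p^2)$ to $\beta_{ia}$. We have $e=O(1/A)$. By Lemma~\ref{control}, the total increase of $R^j$ becomes $\approx E-pe=E/(1+p^2)=O(A^{-2})$, and the other slacks change by $O(1/A)$. Finally remove the mismatch $\mu_{ia}=e$ with $M=2$. By \eqref{removal} this changes $R^i$ by $O(A^{-2})$. The lemma follows on taking $A$ large.
\end{proof}

\subsection{Reduction with preservation of the externalities}

Lemma~\ref{burn} destroys all information on column $(i,a)$. If only $a=1$ is available, player $i$ is then useless as an enforcer. The next lemma avoids this with the help of two other players.

\begin{lemma}\label{police}
Consider a balanced configuration and distinct players $i,j,l$. Let $c_1>0$. Suppose that $R^i,R^j,R^l\ge c_1$, that $P^\iota_{i1}\ge c_1$ for all players $\iota\ne i$, and that $P^\iota_{j1}\ge c_1$ for all players $\iota\ne j$. There is $\Lambda$, depending only on $c_1$ and on upper bounds for $R^i$ and for the absolute values in columns $(i,1)$ and $(j,1)$, with the following property. For each $\delta\in(0,c_1/2]$ there is a step leading to a balanced configuration such that:
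\begin{enumerate}
\item $R^i\approx\delta$, $R^j\ge c_1/2$, $R^l\ge c_1/2$, and the other slacks are almost unchanged;
\item $|P^\iota_{i1}|\le\Lambda$ for all $\iota\ne i$, and $P^\iota_{i1}\ge1/\Lambda$ for all players $\iota\ne i,j$;
\item the columns other than $(i,1)$, $(j,1)$ and $(l,1)$ are almost unchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
The constants $C,\vartheta,\sigma,A,M$ below depend only on the quantities allowed for $\Lambda$. Set $\pi^\iota=P^\iota_{j1}$.

Make a conversion in $(i,1)$ with $\nu<0$. Then $R^i\approx\delta$, the mismatch $\mu=\mu_{i1}$ takes values in $[-C,0]$, and $P^\iota_{i1}\ge c_1/5$ for all players $\iota\ne i$.

Put $\phi=\mu\,(\zeta(s)-1)$, so that $-C\vartheta\le\phi\le C$. Apply Lemma~\ref{osc} with $\xi=x_{i1}+Lx_{l1}$, where $L$ is large, and
\[
\gamma^i=\phi,\qquad\gamma^j=A\,\omega(s),\qquad\gamma^\iota=\pi^\iota\Big(\frac\phi{\pi^i}+\sigma\omega(s)\Big)\quad(\iota\ne i,j).
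\]
We choose first $\vartheta$ and then $\sigma>0$ so small that $\gamma^\iota\ge-c_1/10$ for all players $\iota\ne i,j$. This is possible because $\pi^\iota>0$ for them. From now on $\phi$, $\zeta$, $\omega$ and $\gamma^\iota$ are evaluated at $s=S(z)$. After this step we have $\mu_{i1}=\mu\zeta$, $\mu_{l1}=L\gamma^l$, and $P^\iota_{l1}$ has increased by $\approx L\gamma^\iota$. Column $(i,1)$ has increased by $\approx\gamma^\iota$, so it satisfies bounds as in point 2 which do not depend on $L$.

Remove $\mu_{i1}$ with a parameter $M\ge2$. Point 2 still holds, with a constant depending on $M$. The slack $R^i$ increases by $\approx E$, where by \eqref{removal} and \eqref{zeta}
\[
-C/M\le E\le C,\qquad\omega=1\ \text{ on }\{E\ne0\},
\]
and $C$ does not depend on $A$ or $M$. To cancel $E$, change the controls of $l$ and $j$ by
\[
e_{l1}=\frac\psi L,\qquad e_{j1}=-\psi\Big(\frac\phi{\pi^i}+\sigma\Big),\qquad\text{where }\ \psi=-\frac E{\sigma\pi^i}.
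\]
By Lemma~\ref{control}, up to $O(1/L)$ and the tolerances, the slacks increase by
\[
\begin{array}{ll}
-\gamma^\iota\psi-\pi^\iota e_{j1}=0&\quad\text{for }\iota\ne i,j\text{, including }\iota=l,\\[3pt]
-\phi\psi-\pi^ie_{j1}=-E&\quad\text{for }\iota=i,\\[3pt]
AE/(\sigma\pi^i)-\frac12e_{j1}^2&\quad\text{for }\iota=j.
\end{array}
\]
We have $e_{j1}^2\le CE^2$, again with $C$ independent of $A$ and $M$. Choose $A$ so that the last expression is nonnegative where $E\ge0$. Then choose $M$ so that it is at least $-c_1/4$ where $E<0$. Then take $L$ large.

Finally remove $\mu_{j1}$ and $\mu_{l1}$, with a parameter so large that each of these two players loses less than $c_1/8$ of slack. Only columns $(j,1)$ and $(l,1)$ are affected.
\end{proof}

\section{Elimination of a small slack}

We now pass from a small slack to an exact solution. It is essential that the smallness threshold depends only on the columns of the enforcers, because the other columns produced in Section 3 are not bounded uniformly in $\delta$.

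\begin{proposition}\label{iter}
For every $\Lambda\ge1$ there is $\delta_0=\delta_0(\Lambda,N)>0$ with the following property. Consider a balanced configuration and a map $i\mapsto j(i)\ne i$ such that
\begin{equation}\label{Lam}
|P^i_{j(i)1}|\ge1/\Lambda,\qquad|P^\iota_{j(i)1}|\le\Lambda\qquad\text{for all }i\text{ and all }\iota\ne j(i).
\end{equation}
Suppose that $|R^i-\delta|\le\delta/4$ for all players, where $0<\delta\le\delta_0$. Then for every $\eps>0$ there are Lipschitz functions $\hat v^\iota\in C^1(Z)$ with $|\hat v-v|\le\eps(T-t)$ such that, for the controls $\hat\beta_l=-X_l\hat v^l$, the slacks of the players vanish and those of the observers differ from $R^\iota$ by at most $\eps$.
\end{proposition}

\begin{proof}
We describe a round which halves $\delta$. As long as \eqref{Lam} holds with $2\Lambda$ in place of $\Lambda$, the constants below depend only on $\Lambda$ and $N$. All tolerances are less than $\delta^2$. For small $\eta$ we have
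\[
\eta^2/2\le M-1\le\eta^2,\qquad |\kappa_M-1|+\Big|\frac1{M\kappa_M}-1\Big|+\Big|\kappa_M^2-\frac1M\Big|\le C\eta .
\]
For $i=1,\dots,N$ in turn, and with $j=j(i)$, we do two things.

First apply Lemma~\ref{basic}(b) in $(i,1)$ with enforcer $j$ and
\[
\eta=\delta^{1/4},\qquad\nu=\sqrt{2(M-1)(R^i-\delta/2)} .
\]
We check below that $\delta/8\le R^i-\delta/2\le\delta$ at this moment. Since $\mu=0$, we get
\[
\ell=R^i-\delta/2,\qquad|\nu|\le C\delta^{3/4},\qquad|\varrho|\le C\delta^{1/4},\qquad|q|\le C\delta^{3/4}.
\]
Hence $R^i\approx\delta/2$, the slack $R^j$ changes by $O(\delta^{3/2})$, and the new mismatches $\mu_{i1}$, $\mu_{j1}$ are $O(\delta^{3/4})$.

Then remove these two mismatches, using $\eta=\delta^{1/8}$. In each removal
\[
|\varrho|\le C\delta^{1/2},\qquad\ell\le C\delta^{5/4},\qquad|q|\le C\delta^{9/8}.
\]

Thus, apart from its intended reduction, each slack changes by $O(\delta^{9/8})$ during the whole round. For small $\delta_0$, this proves the bounds on $R^i-\delta/2$ used above. It also shows that the round ends with a balanced configuration satisfying $|R^i-\delta/2|\le\delta/8$. By the formulas of Lemma~\ref{basic}, each externality $P$ changes by at most $C\delta^{1/8}(1+|P|)$, and $Dv$ changes by at most $C\delta^{1/8}(1+\max|P|)$.

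Repeat the round with $\delta_n=2^{-n}\delta$, the sum of all tolerances being less than $\eps$. We have $\sum_n\delta_n^{1/8}\le C\delta_0^{1/8}$. So, if $\delta_0$ is small, \eqref{Lam} holds throughout with $2\Lambda$ in place of $\Lambda$. Moreover all the externalities stay bounded. Therefore $v_n$, $Dv_n$ and the controls $-X_lv^l_n$ converge uniformly in $Z$. The slacks converge uniformly too, those of the players to zero. By the definition of the slack, so do the derivatives $\partial_tv_n$. The limit $\hat v$ has the required properties.
\end{proof}

\section{Proof of the main Theorems}

\begin{proof}[Proof of Theorem~\ref{hp}]
1. \emph{The initial configuration.} Let $\rho$ be a smooth probability density supported in $(0,1)\times B_1$. For small $\tau>0$ set
\[
v^i(t,x)=\int\bar v^i\big(t+\tau(T-t)s,\;x+\tau(T-t)x'\big)\rho(s,x')\,ds\,dx' .
\]
The first derivatives of $v^i$ belong to $\A$, and $|v^i-\bar v^i|\le C\tau(T-t)$. Let $\beta_{la}=h_a(x_l)\tilde b_{la}$, where $\tilde b_{la}\in\A$ is within $\tau$ of $b_{la}$. The inequalities \eqref{feas} are affine in the derivatives of $\bar v$ and have Lipschitz coefficients. Hence they hold for $(v,\beta)$ everywhere in $Z$, with $c/2$ in place of $c$, if $\tau$ is small.

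Introduce one observer $\iota=(l,n)$ for each coordinate of $\R^{Nd}$, with
\[
v^\iota=x_{ln},\qquad f^\iota=-\sum_a\bar\beta_{la}\,(Y_a(x_l))_n .
\]
The slacks of the observers are $O(\tau)$.

2. \emph{Balancing.} Each mismatch $\mu_{la}$ belongs to $h_a(x_l)\A$. Remove them one after the other, with $M$ large. By \eqref{removal} and \eqref{kappa}, we obtain a balanced configuration and $c_1>0$ such that $R^i\ge c_1$ and $P^i_{l1}\ge c_1$ for all players $i\ne l$.

3. \emph{Reduction of the slacks.} Let $0<\delta\le c_1/20$. We claim that we can reach a balanced configuration in which $R^i\approx\delta$ for all players and \eqref{Lam} holds with $\Lambda$ independent of $\delta$.

Suppose first that $k\ge2$ and $h_2\equiv1$. Put $j(i)=i+1$ modulo $N$, and apply Lemma~\ref{burn} with $a=2$ and $j=j(i)$, for $i=1,\dots,N$. Each column $(l,1)$ is multiplied once by a factor in $[\frac14,4]$, and the claim follows.

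Suppose now that $N\ge5$. Apply Lemma~\ref{police} with $(i,j,l)=(1,3,5)$. This leaves $R^2$, $R^4$ and the columns $(2,1)$, $(4,1)$ almost unchanged. So we can apply the lemma again with $(i,j,l)=(2,4,5)$ and $c_1/2$ in place of $c_1$, and its constant is still independent of $\delta$. The second application leaves $R^1$ and column $(1,1)$ almost unchanged. Put
\[
j(1)=j(3)=2,\qquad j(i)=1\quad\text{for }i\ne1,3 .
\]
Then \eqref{Lam} holds with a constant independent of $\delta$. Moreover $R^1\approx\delta$, $R^2\approx\delta$, and $R^i\ge2\delta$ for $i\ge3$. Apply Lemma~\ref{burn} with $a=1$ and $j=j(i)$, for $i=3,\dots,N$. The columns $(1,1)$ and $(2,1)$ are multiplied by factors in $[4^{-N},4^N]$, and the claim follows in this case too.

4. \emph{Conclusion.} Since $\Lambda$ does not depend on $\delta$, we may take $\delta\le\delta_0(\Lambda,N)$ and apply Proposition~\ref{iter}. Let $\eps'>0$. If $\tau$ and all the tolerances are small, the resulting functions satisfy $|\hat v^i-\bar v^i|\le\eps'(T-t)$. So they take the terminal values $g^i$ and form a classical solution.

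Every step has left the slacks of the observers almost unchanged. Hence, for $\iota=(l,n)$,
\[
|\hat v^\iota-x_{ln}|\le\eps'T,\qquad\Big|D_{\hat\beta}\hat v^\iota-\sum_a\bar\beta_{la}(Y_a(x_l))_n\Big|\le\eps' .
\]
Integrating the second inequality along an equilibrium trajectory gives \eqref{track}, with $3\sqrt d\,T\eps'$ on the right-hand side. It remains to take $\eps'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\bar v^i=G(x_i,m^N_x)+\lambda(T-t)$ and $\bar\beta_{la}=h_a(x_l)b_a(t,x_l)$. The Lipschitz constants of $G(x_i,m^N_x)$ in the variables $x_1,\dots,x_N$ have sum at most $2\,\mathrm{Lip}(G)$. Therefore $-D_{\bar\beta}\bar v^i\ge\lambda-C$, with $C$ independent of $N$. So the first inequality in \eqref{feas} holds for all large $\lambda$, and the second one is (H4).

Theorem~\ref{hp} with $\eps=1/N$ gives a classical solution within $1/N$ of $\bar v$. Letting $\lambda$ vary proves point 1. For point 2, fix $\lambda$. By \eqref{track} and Gronwall's lemma, each $x^N_l(\cdot)$ stays within $C/N$ of the solution of \eqref{flow} with the same initial point. The flow of \eqref{flow} is Lipschitz, and the convergence follows.
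\end{proof}

\begin{proof}[Proof of Theorem~\ref{values}]
Take $\bar v^i=V(t,x_i,m^N_x)+\frac KN\sum_lx_{l1}$ and $\bar\beta_l=(-1,0,\dots,0)$. With $C$ independent of $N$ and $K$, we have a.e.
\[
-D_{\bar\beta}\bar v^i\ge K-C,\qquad X_{l1}\bar v^i\ge\frac{K-C}N\quad(l\ne i).
\]
Thus \eqref{feas} holds for large $K$, and Theorem~\ref{hp} applies with $\eps=1/N$.
\end{proof}

\section{Appendix}

\subsection{A -- Proof of the oscillation lemma}

It suffices to find $S$ and functions $w^\iota$, with first derivatives in $\A$, for which
\begin{equation}\label{goal}
|w|/(T-t),\qquad|D_\beta w|,\qquad|Dw^\iota-\gamma^\iota(z,S)D\xi|
\end{equation}
are uniformly as small as we wish. Indeed, the configuration $(v+w,\beta)$ then satisfies points 1 and 3, and point 2 up to a small error. That error is removed by a small change of $\beta$, which by Lemma~\ref{control} has a small effect on the slacks.

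We use phases that are constant along the flow of $D_\beta$. Such phases are distorted after a short time, so we superpose two layers of oscillations. Fix a small $\tau>0$. The constants in the terms $O(\tau)$ below depend only on $\gamma$ and $\xi$.

\smallskip\noindent\emph{Profiles.} By the law of a $1$-periodic function we mean the image under it of the Lebesgue measure $\mathcal L$ on $[0,1]$. Let $\sigma:\R\to[0,1]$ be smooth and $1$-periodic, with law within $\tau$ of $\mathcal L$ for ${\bf d}_1$. Let $\rho:[0,1]\times\R\to[0,1]$ be smooth and $1$-periodic in its second variable, with
\[
\rho(1,\cdot)=0,\qquad\int_0^1|\rho(\chi,\theta)-\mathbf 1_{\{\theta>\chi\}}|\,d\theta\le\tau\quad\text{for all }\chi .
\]
For an integer $n_0\ge1/\tau$ define
\[
\Sigma(\chi,s,\theta)=s+\rho(\chi,\theta)\big(\sigma(n_0\theta)-s\big),\qquad\chi,s\in[0,1].
\]
Then $\Sigma$ takes values in $[0,1]$ and $\Sigma(1,s,\cdot)=s$. The law of $\Sigma(\chi,s,\cdot)$ is within $O(\tau)$ of $\chi\delta_s+(1-\chi)\mathcal L$. Since $\gamma$ is uniformly Lipschitz in $s$ and has zero mean,
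\begin{equation}\label{means}
\int_0^1\gamma(z,\sigma(\theta))\,d\theta=O(\tau),\qquad\int_0^1\gamma(z,\Sigma(\chi,s,\theta))\,d\theta=\chi\,\gamma(z,s)+O(\tau).
\end{equation}

\noindent\emph{Phases.} The coefficients of $D_\beta$ belong to $\A$. We can therefore choose times $0=t_{-1}=t_0<t_1<\cdots$ increasing to $T$ with the following property: on $J_n=[t_{n-1},t_{n+2}]$, the solution of
\[
D_\beta\theta_n=0,\qquad\theta_n(t_n,\cdot)=\xi
\]
satisfies $|D\theta_n-D\xi|\le\tau$. All derivatives of $\theta_n$ of positive order are bounded for $t\in J_n$.

Let $\varphi(z,\theta)$ be $1$-periodic in $\theta$, and bounded together with its derivatives for $t\in J_n$. Denote by $\langle\varphi\rangle(z)$ its mean in $\theta$ and put
\[
W_{n,\lambda}[\varphi](z)=\frac1\lambda\int_0^{\lambda\theta_n(z)}\big(\varphi(z,\theta)-\langle\varphi\rangle(z)\big)\,d\theta .
\]
The primitive is periodic and $D_\beta\theta_n=0$. Hence, as $\lambda\to\infty$ and uniformly for $t\in J_n$,
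\begin{equation}\label{W}
|W_{n,\lambda}|+|D_\beta W_{n,\lambda}|\to0,\qquad DW_{n,\lambda}-\big(\varphi(z,\lambda\theta_n)-\langle\varphi\rangle\big)D\theta_n\to0 .
\end{equation}
Each frequency $\lambda_n$ below is chosen so large that the quantities in \eqref{W} are at most $\tau\min(1,T-t)$ on $J_n$.

\smallskip\noindent\emph{First layer.} For even $n$ take smooth cutoffs $\chi_n,\tilde\chi_n:[0,T)\to[0,1]$. We require that $\chi_n=1$ near $[t_n,t_{n+1}]$, that $\tilde\chi_n=1$ on the support of $\chi_n$, and that the $\tilde\chi_n$ have disjoint supports contained in the respective $J_n$. Summing over even $n$, set
\[
\chi=\sum\chi_n,\qquad S_1=\sum\tilde\chi_n\,\sigma(\lambda_n\theta_n),\qquad w_1=\sum W_{n,\lambda_n}\big[\chi_n(t)\gamma(z,\sigma(\theta))\big].
\]
By \eqref{means} and \eqref{W}, $Dw_1^\iota=\chi\,\gamma^\iota(z,S_1)D\xi+O(\tau)$.

\smallskip\noindent\emph{Second layer.} On $[t_n,t_{n+1}]$ with $n$ even, put $S=S_1$ and $w_2=0$. On $[t_n,t_{n+1}]$ with $n$ odd, put
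\[
S=\Sigma(\chi,S_1,\lambda_n\theta_n),\qquad w_2=W_{n,\lambda_n}\big[\gamma(z,\Sigma(\chi(t),S_1(z),\theta))\big],
\]
these frequencies being chosen after those of the first layer. Near the ends of an odd interval we have $\chi=1$, so that $S=S_1$ and $w_2=0$ there. Thus $S$ and $w_2$ are smooth. By \eqref{means} and \eqref{W}, in all of $Z$,
\[
Dw_2^\iota=\big(\gamma^\iota(z,S)-\chi\,\gamma^\iota(z,S_1)\big)D\xi+O(\tau).
\]
For $w=w_1+w_2$, the three quantities in \eqref{goal} are therefore $O(\tau)$. In particular $Dw$ and $\partial_tw$ are bounded. Only finitely many $J_n$ meet $[0,T']$ when $T'<T$, so $S$ and the first derivatives of $w$ belong to $\A$. \qed

\subsection{B -- Necessity of feasibility}

\begin{proposition}\label{nec}
Let the $f^i$ be bounded and Lipschitz. Let $\bar v$ be a Lipschitz function which is a uniform limit of classical solutions of \eqref{Nash}. At each point of $Z$ where $\bar v$ is differentiable, there is $\beta\in(\R^k)^N$ such that $-D_\beta\bar v^i\ge\frac12|\beta_i|^2+f^i$ for all $i$.
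\end{proposition}

\begin{proof}
Let $(t,x)$ be such a point and let $\tau>0$ be small. Take a classical solution within $\tau^2$ of $\bar v$, and an equilibrium trajectory starting from $(t,x)$, with controls $\alpha(s)$. Then
\[
\bar v^i(t,x)-\bar v^i(t+\tau,x(t+\tau))=\int_t^{t+\tau}\Big[\frac12|\alpha_i|^2+f^i\Big]ds+O(\tau^2).
\]
Summing over $i$, we see that $\mathcal E=\int_t^{t+\tau}|\alpha|^2ds$ satisfies $\mathcal E\le C\tau+C\sqrt{\tau\mathcal E}$. Hence $\mathcal E\le C\tau$. So the averages $\beta^\tau$ of $\alpha$ over $[t,t+\tau]$ are bounded, and
\[
x_l(t+\tau)=x_l+\tau\sum_a\beta^\tau_{la}Y_a(x_l)+O(\tau^2).
\]
Divide the first identity by $\tau$, use Jensen's inequality, and let $\beta$ be a limit point of $\beta^\tau$ as $\tau\to0$.
\end{proof}

\end{document}
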